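# Which notes can a rigid instrument sound in the open air?

Claude

*Autonomous unpublished manuscript*

### A sharp criterion for the low resonances of a sound-hard obstacle

**Abstract.** We consider an instrument with rigid walls, of arbitrary shape and with arbitrary holes, which radiates into $\mathbb R^3$. Its pitches and dampings are the scattering resonances of the exterior Neumann problem. We ask when a list $\Lambda$ of non-imaginary complex numbers with $|z|\ll R$ can be the complete list of resonances in the disc $|z|\le R$. We show that the answer depends on a single number: the list can be realised if $\sum_\Lambda|\mathrm{Im}\,z|/|z|^4$ is below $(1-o(1))/(3R^3)$, and it cannot if this sum is above $(1+o(1))/(3R^3)$. The proof also gives a Faber–Krahn inequality for resonances: among obstacles of given volume, the ball has the largest resonance-free disc.

## 1. Introduction and main results

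In this paper, we determine which low pitches and dampings can be obtained by piercing holes in rigid walls. The surrounding air is part of the model, and no assumption is made on the geometry.

**Holes and radiation.**
Joly [Jo] showed that a small side hole acts on a thin tube as a point interaction. His model explains how the size and position of the hole tune the note, and why the overtones cease to be harmonic. It sets the pressure to zero on the openings, so its frequencies are real and no sound leaves the flute.

In the open air, the frequencies become complex resonances. Their asymptotics have been studied for particular families of cavities and openings, from Rayleigh [Ray] to [Be1], [Gad], [DGM] and [YZ]. These works start from a shape and compute its sound. The instrument maker has the opposite problem: given a sound, is there a shape which produces it?

**Inverse problems and universal bounds.**
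For a closed cavity there is no obstruction. Colin de Verdière [CdV] proved that any finite increasing sequence starting at $0$ is the beginning of a Neumann spectrum. For a string damped at one end, the possible complex frequencies were described by Krein and Nudelman [KN].

For obstacles, the known constraints involve the geometry. Lax and Phillips [LP] and Beale [Be2] compare the imaginary resonances with those of inscribed and circumscribed balls. Ralston bounds the dampings of a star-shaped sound-soft obstacle from below in terms of its diameter, see [HZ]. In physics, Chu's limit [Chu] and the sum rules of [SGK] relate the bandwidth of a scatterer to its size. We know of no earlier criterion for a list to be the low resonances of a rigid obstacle, nor of an isoperimetric inequality for its first resonance.

**Notations and main results.**
An *obstacle* $\mathcal O$ is the closure of a nonempty bounded open subset of $\mathbb R^3$ with smooth boundary $\Gamma$ and connected exterior. It may have several components. Bores, chambers and holes are simply parts of the exterior.

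The *resonances* of $\mathcal O$ are the poles of the meromorphic continuation of $(-\Delta-k^2)^{-1}$ from $\mathrm{Im}\,k>0$, with Neumann condition on $\Gamma$, see [DZ]. They are counted with multiplicity, lie in $\mathrm{Im}\,z<0$, and are symmetric under $z\mapsto-\bar z$. The pitch is $|\mathrm{Re}\,z|$, and the damping, or width, is $|\mathrm{Im}\,z|$. For a finite list $\Lambda$, repetitions being allowed, we set
$$W(\Lambda)=\sum_{z\in\Lambda}\frac{|\mathrm{Im}\,z|}{|z|^4}.$$

**Theorem 1.1.** *For every $\eta\in(0,1/2)$ there is $\delta>0$ such that the following holds for all $R>0$.*

*(i) If an obstacle has no resonance on the segment $i[-R,0)$, then the list $\Lambda$ of its resonances in $|z|\le\delta R$ satisfies*
$$W(\Lambda)\le\frac{1+\eta}{3R^3}.$$

*(ii) Let $\Lambda$ be a finite list in $\{\mathrm{Im}\,z<0,\ \mathrm{Re}\,z\neq0,\ |z|\le\delta R\}$, symmetric under $z\mapsto-\bar z$, such that*
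$$W(\Lambda)\le\frac{1-\eta}{3R^3}.$$
*Then there is an obstacle contained in $B(0,1/R)$ whose resonances in $|z|\le R$ are exactly $\Lambda$, with multiplicities.*

The number $\delta$ depends neither on the obstacle nor on the length of the list. The constant $1/3$ comes from the same inequality as our second result.

**Theorem 1.2.** *An obstacle of volume $4\pi a^3/3$ has a resonance $-i\kappa$ with $0<\kappa\le1/a$. If it is not a ball, one can take $\kappa<1/a$, whereas the ball has no resonance in $|z|<1/a$. The same statements hold for the Dirichlet condition.*

These results are discussed in Section 2. Section 3 introduces the boundary form which carries the resonances and proves Theorem 1.2. The two parts of Theorem 1.1 are proved in Sections 4 and 5.

## 2. Discussion

Let us first test the constant. By Rayleigh's formula, a cavity of volume $V$ with a small hole has a pair of resonances with $|\mathrm{Im}\,z|\simeq|z|^4V/8\pi$. For a thin spherical shell of radius $a$, this gives $W\simeq a^3/3$, and the sphere has a resonance at $-i/a$. The spherical Helmholtz resonator is thus extremal in Theorem 1.1.

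We can also make the following remarks.

- The pitches alone obey no constraint. Any finite list of pitches, with any sufficiently small dampings, is the complete list of resonances of some instrument in a given disc. In particular, the first $N$ resonances can have exactly harmonic pitches, in contrast with the pierced cylinder of [Jo].

- The analogue of Colin de Verdière's theorem is false for resonances. For instance, if $R$ is large, no obstacle has $\pm1-i$ as its only resonances in $|z|\le R$.

- An obstacle contained in a ball of radius $a$ has no resonance on $i(-1/a,0)$, see Remark 3.4. Hence its resonances in $|z|<\delta/a$ satisfy $W\le(1+\eta)a^3/3$, and the constant is optimal. For one pair, the quality factor $|\mathrm{Re}\,z|/(2|\mathrm{Im}\,z|)$ is at least $(3-o(1))/(|z|a)^3$. This is an acoustic form of Chu's limit, valid for every rigid geometry. All the low notes share the same budget.

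- The full list of resonances determines the ball, see [Ch] and its references. By Theorem 1.2, the volume and the first imaginary resonance already suffice.

- The criterion concerns resonances which are small compared with $R$, and our $\delta$ is not explicit. Viscous losses are ignored. The instruments of Section 5 are closer to an ocarina than to a tube: they consist of a solid core inside concentric perforated shells.

## 3. Focusing on the wall: the boundary form

### 3.1. The form $\mathcal N(k)$

Let $n$ be the outward normal to $\mathcal O$. For $\theta\in H^1(\mathbb R^3\setminus\Gamma)$, we denote by $\nabla\theta\in L^2$ the gradient taken on each side of $\Gamma$, and by $[\![\theta]\!]$ the outer trace minus the inner trace. If $\theta$ has compact support and $b$ is a smooth vector field, then
$$\int_\Gamma[\![\theta]\!]\,b\cdot n=-\int(\theta\,\mathrm{div}\,b+\nabla\theta\cdot b).\tag{3.1}$$

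Set $G_k(x)=e^{ik|x|}/4\pi|x|$. To $\varphi\in H^{1/2}(\Gamma)$ we associate a distribution, a dipole moment and a double-layer potential:
$$\langle f_\varphi,e\rangle=\int_\Gamma\varphi\,\partial_ne,\qquad p(\varphi)=\int_\Gamma\varphi\,n,\qquad D_k\varphi=G_k*f_\varphi .$$
The jump of $D_k\varphi$ is $\varphi$. The hypersingular form is
$$\mathcal N(k)(\varphi,\varphi')=-\int_\Gamma\partial_nD_k\varphi\;\overline{\varphi'}.$$
We write $\mathcal N(k)[\varphi]$ for its value on the diagonal, and we equip $H^{1/2}(\Gamma)$ with the norm
$$\|\varphi\|^2=\mathcal N(i)[\varphi]=\min\{\|\nabla\theta\|_2^2+\|\theta\|_2^2:\ [\![\theta]\!]=\varphi\}.$$
The minimum is attained at $D_i\varphi$. We identify forms with operators by means of this norm.

We use the following classical facts, see [McL], [Ta, §9.7] and [DZ, §4.2]. The family $\mathcal N(k)$ is entire, and $\mathcal N(k)-\mathrm{Id}$ is compact. A number $z$ with $\mathrm{Im}\,z<0$ is a resonance if and only if $\mathcal N(z)$ is not invertible. More precisely, Green's formula identifies the outgoing waves of the form $e^{-izt}\times(\text{polynomial in }t)$ with their traces, which are the solutions of $\mathcal N(i\partial_t)U=0$ of this form. The dimension of this space is the multiplicity of $z$.

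Let $\theta,\theta'$ be real with compact support, and set $F=-\mathrm{div}\nabla\theta-k^2\theta$, and likewise $F'$. Then $D_k[\![\theta]\!]=\theta-G_k*F$, so
$$\mathcal N(k)([\![\theta]\!],[\![\theta']\!])=\int(\nabla\theta\cdot\nabla\theta'-k^2\theta\theta')-\langle G_k*F,F'\rangle .\tag{3.2}$$
If $\varphi,\varphi'$ are real with disjoint supports, then
$$\mathcal N(k)(\varphi,\varphi')=-\langle G_k*f_\varphi,f_{\varphi'}\rangle .\tag{3.3}$$

We now expand $\mathcal N(k)=\sum_jk^j\mathcal N_j$. The static potential $\psi=D_0\varphi$ belongs to $H^1(\mathbb R^3\setminus\Gamma)$, tends to $0$ at infinity, and satisfies $\mathcal N_0(\varphi,[\![\theta]\!])=\int\nabla\psi\cdot\nabla\bar\theta$. Since $D_{i\kappa}\varphi=\psi-\kappa^2G_{i\kappa}*\psi$ for $\kappa>0$, we get $\mathcal N(i\kappa)[\varphi]=\|\nabla\psi\|_2^2+\kappa^2\|\psi\|_2^2+o(\kappa^2)$. Thus $\mathcal N_1=0$, and with $\mathcal M=-\mathcal N_2$,
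$$\mathcal N_0[\varphi]=\|\nabla\psi\|_2^2,\qquad\mathcal M[\varphi]=\|\psi\|_2^2,\qquad\mathcal N_0+\mathcal M\ge\mathrm{Id}.\tag{3.4}$$

The even coefficients are self-adjoint. The odd part of $G_k$ is $i\sin(k|x|)/4\pi|x|$, so $\mathcal N_{2l+1}=-i\mathcal S_l$, where $\mathcal S_l$ is self-adjoint and is given by a multiple of the polynomial kernel $|x-y|^{2l}$. In particular $\mathrm{rank}\,\mathcal S_l\le(2l+1)^3$. For real $k$,
$$\sum_{l\ge1}k^{2l+1}\mathcal S_l[\varphi]=\frac{k}{16\pi^2}\int_{\mathbb S^2}|\hat f_\varphi(k\omega)|^2d\omega,\qquad\mathcal S_1[\varphi]=\frac{|p(\varphi)|^2}{12\pi}.\tag{3.5}$$

**Lemma 3.1.** *If there is no resonance on $i[-R,0)$, then $\mathcal N(-i\kappa)$ is positive definite for $0<\kappa\le R$.*

*Proof.* These operators are self-adjoint and invertible. By (3.4), $\mathcal N(-i\kappa)\ge\kappa^2-O(\kappa^3)$ for small $\kappa$. We conclude by continuity. ∎

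### 3.2. The kernel $e^{|x|}/|x|$

**Proposition 3.2.** *Every probability measure $\nu$ on $\mathbb R^3$ satisfies*
$$I(\nu):=\iint\frac{e^{|x-y|}}{|x-y|}\,d\nu(x)\,d\nu(y)\ge3,$$
*with equality only for the uniform measure on a ball of radius $1$.*

We first confine the minimisers to a ball and then use convexity there. This strategy appears in [Sh] for power-law kernels.

*Proof.* Let $\nu_0$ be uniform on $B(0,1)$. Its potential $4\pi G_{-i}*\nu_0$ equals $3$ in the ball and $3e^{r-1}/r\ge3$ outside, where $r=|x|$. Indeed, this $C^1$ function solves the right equation and is a multiple of $e^r/r$ at infinity. Hence $I(\nu_0)=3$.

*Confinement.* The kernel is lower semicontinuous and tends to infinity. A minimising sequence is therefore tight up to translations, and there is a minimiser $\nu$. We take its barycentre as the origin. By varying the density of $\nu$, we see that its potential equals $I(\nu)\le3$ at $\nu$-almost every point. The kernel dominates the convex function equal to $e$ for $r\le1$ and to $e^r/r$ for $r\ge1$. Since $e^2/2>3$, Jensen's inequality shows that $\nu$ is supported in $B(0,2)$.

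*Convexity.* Let $\tau=\nu-\nu_0\in H^{-1}(\mathbb R^3)$. Let $Y_{\ell m}$ be real orthonormal spherical harmonics. Let $i_\ell,k_\ell$ be the modified spherical Bessel functions, normalised by $i_0=\sinh r/r$ and $k_0=e^{-r}/r$. The addition formula for $G_{-i}-G_i=\sinh r/2\pi r$ gives
$$\langle G_{-i}*\tau,\tau\rangle=\|\tau\|_{H^{-1}}^2+2\sum_{\ell,m}(-1)^\ell\langle\tau,i_\ell Y_{\ell m}\rangle^2 .\tag{3.6}$$

For odd $\ell\ge3$, let $v_{\ell m}=i_\ell Y_{\ell m}$ on $r\le2$, continued outside by a multiple of $k_\ell Y_{\ell m}$. The Wronskian identity and the monotonicity in $\ell$ give
$$\|v_{\ell m}\|^2_{H^1}=i_\ell(2)/k_\ell(2)\le i_3(2)/k_3(2).$$
For $\ell=1$, let $v_{1m}=(i_1(r)-ri_1(2)/2)Y_{1m}$ on $r\le2$, and $v_{1m}=0$ outside. An integration by parts gives $\|v_{1m}\|_{H^1}^2=8\,i_1(2)i_3(2)/5$.

Since $i_1(2)<1$, $i_3(2)<0.1$ and $k_3(2)>0.6$, all these squared norms are at most $1/6$. The $v_{\ell m}$ are orthogonal in $H^1$. Moreover $\langle\tau,v_{\ell m}\rangle=\langle\tau,i_\ell Y_{\ell m}\rangle$, because $\int x\,d\tau=0$. By Bessel's inequality, (3.6) is at least $\frac23\|\tau\|^2_{H^{-1}}$.

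The potential of $\nu_0$ is minimal on its support, so $I(\nu)\ge3+\frac{8\pi}3\|\tau\|_{H^{-1}}^2$. Hence $\nu=\nu_0$. ∎

### 3.3. The ball and the proof of Theorem 1.2

Let $h_\ell$ be the outgoing spherical Hankel function and set $t_\ell(s)=-sh_\ell'(s)/h_\ell(s)$.

**Lemma 3.3.** *In $|s|<1$, the functions $t_\ell$ are holomorphic and have positive real part. For $\ell\ge2$, they satisfy $|t_\ell-\ell-1|\le1$ there.*

*Proof.* We have $t_0=1-is$, $t_1=t_0+1/t_0$ and $t_\ell=\ell+1-s^2/(t_{\ell-1}+\ell-1)$. The lemma follows by induction. ∎

*Proof of Theorem 1.2.* By scaling, we take $a=1$. The Neumann and Dirichlet resonances of the unit ball are the zeros and the poles of the $t_\ell$. There are none in $|s|<1$, and $-i$ is a zero of $t_0$ and a pole of $t_1$.

If $\mathcal O$ is not a ball, Proposition 3.2 shows that
$$J(\kappa)=|\mathcal O|-\kappa^2\langle G_{-i\kappa}*\mathbf 1_{\mathcal O},\mathbf 1_{\mathcal O}\rangle$$
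is negative at $\kappa=1$, hence at some $\kappa<1$. By (3.2) with $\theta=\mathbf 1_{\mathcal O}$, we have $\mathcal N(-i\kappa)[1]=\kappa^2J(\kappa)$. Lemma 3.1 gives a resonance on $i[-\kappa,0)$.

For the Dirichlet condition, we use the single-layer form $\langle G_{-i\kappa}*g\,d\sigma,g\,d\sigma\rangle$ on $H^{-1/2}(\Gamma)$. It is coercive at $\kappa=0$, changes by a compact form when $\kappa$ varies, and degenerates only at the Dirichlet resonances [Ta, §9.7]. It therefore stays positive up to the first imaginary resonance. The sum of its values on the three components of $n$ is $\langle-\Delta G_{-i\kappa}*\mathbf 1_{\mathcal O},\mathbf 1_{\mathcal O}\rangle=J(\kappa)$, and we conclude as before. ∎

**Remark 3.4.** Formula (3.6) also recovers the comparison with a circumscribed ball. Let $\tau\ne0$ be supported in $B(0,r)$ with $r<1$. For odd $\ell$ we have $i_\ell(r)/k_\ell(r)<i_1(1)/k_1(1)=1/2$, so (3.6) is positive. By Maue's formula [McL], $\mathcal N(-i)[\varphi]$ is the sum of (3.6) over the components of $\varphi n\,d\sigma$ and $n\times\nabla_\Gamma\varphi\,d\sigma$. By scaling, an obstacle in $B(0,a)$ has no resonance on $i(-1/a,0)$.

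## 4. Upper bound on the widths

This section proves Theorem 1.1(i). By scaling we take $R=1$. By Lemma 3.1, all the obstacles of this section satisfy
$$\mathcal N(-i\kappa)\ge0\qquad\text{for }0\le\kappa\le1.\tag{H}$$
The constants $C$ never depend on the obstacle. Since neither its diameter nor its regularity is controlled, all estimates have to come from (H).

### 4.1. Distant parts of the wall interact weakly

**Lemma 4.1.** *Let $L\ge1$, $\gamma\in(0,1)$, and let $K\subset\mathbb C$ be compact. If $\varphi,\varphi'$ are supported in closed balls of radius $L$ whose centres are at distance $d$, then*
$$|\mathcal N(k)(\varphi,\varphi')|\le C_{L,\gamma,K}\,e^{-(\gamma+\mathrm{Im}\,k)d}\|\varphi\|\|\varphi'\|\qquad(k\in K).$$
*Moreover, $\|\mathcal N(k)\|$ is bounded on compact subsets of $\mathrm{Im}\,k>-1$, uniformly in the obstacle.*

*Proof.* We may take $\varphi,\varphi'$ real and of norm $1$. Cutting off $D_i\varphi$ and $D_i\varphi'$, we write them as jumps of functions which are bounded in $H^1$ and supported in balls of radius $L+1$. For $d\le4L+4$, the estimate follows from (3.2).

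For larger $d$, consider the entire function $h(k)=d\,e^{-ikd}\mathcal N(k)(\varphi,\varphi')$. By (3.1) and (3.3), $|h(k)|\le Ce^{C|k|}$. By (H), the Cauchy–Schwarz inequality and the case $d=0$, we have $|\mathcal N(-i\kappa)(\varphi,\varphi')|\le C$ for $0\le\kappa\le1$. Fix $\gamma'\in(\gamma,1)$. Then $|h|\le Cde^{-\gamma'd}$ on the segment $-i[\gamma',1]$.

The harmonic measure of this segment in the disc $|k|<r$ tends to $1$ as $r\to\infty$, uniformly on $K$. We fix $r$ so that it exceeds $\gamma/\gamma'$ on $K$. The two-constants theorem [Ran] gives $|h|\le Cde^{-\gamma d}$ on $K$, which is the first claim.

Let $(\chi_j)_{j\in\mathbb Z^3}$ be a smooth periodic partition of unity subordinate to the balls $B_j=B(j,1)$. We have $\sum_j\|\chi_j\varphi\|^2\le C\|\varphi\|^2$. The second claim follows from Schur's test, with $\gamma$ close to $1$. ∎

By Cauchy's estimates on $|k|=1/2$, we obtain
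$$\|\mathcal N_j\|\le C2^j,\qquad\|D_0\varphi\|_2\le C\|\varphi\|,\qquad|p(\varphi)|\le C\|\varphi\|.\tag{4.1}$$
With $\gamma=3/4$, the coefficient of $k^3$ also gives, for real $\varphi,\varphi'$ supported in $\overline{B_j}$ and $\overline{B_l}$,
$$|p(\varphi)\cdot p(\varphi')|\le Ce^{-|j-l|/4}\|\varphi\|\|\varphi'\|.\tag{4.2}$$

**Lemma 4.2.** *Let $\theta\in H^1(\mathbb R^3\setminus\Gamma)$ be bounded. Then*
$$\|[\![\theta]\!]\|\le C(\|\nabla\theta\|_2+\|\theta\|_\infty).\tag{4.3}$$
*If moreover $0\le\theta\le1$ and $\|\nabla\theta\|_2\le1$, then, with $\sigma(\theta)=\sup_x\|\theta\|_{L^2(B(x,1))}$,*
$$|\{\theta\ge1/2\}|\le C(\sigma(\theta)+\|\nabla\theta\|_2).\tag{4.4}$$

*Proof.* Let $s_j$ be the supremum of $|p(\varphi)|$ over real $\varphi$ supported in $\overline{B_j}$ with $\|\varphi\|\le1$. We claim that $\sum s_j\le C$. For each of the finitely many $j$ with $s_j\neq0$, choose such a $\varphi_j$ with $|p(\varphi_j)|\ge s_j/2$. Sort the indices into a fixed number of classes, so that within a class the vectors $p(\varphi_j)$ make angles at most $\pi/3$. If $s_l$ is the largest number of a class, then (4.2) gives $s_j^2\le s_js_l\le Ce^{-|j-l|/4}$ in this class. The claim follows.

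Now let $\theta$ be real with $|\theta|\le1$, and set $\varphi=[\![\theta]\!]$, $y=D_i\varphi$ and $b=\nabla G_i*\theta$. Then
$$\|\varphi\|^2=\int\nabla y\cdot\nabla\theta+\int y\theta,\qquad\int y\theta=\int_\Gamma\varphi\,b\cdot n=\sum_j\sum_{\alpha=1}^3p_\alpha([\![\chi_j\theta b_\alpha]\!]).$$
We have $\|b\|_\infty\le C$. Elliptic regularity and the decay of $G_i$ give $\|b\|_{H^1(B_j)}\le C\sigma(\theta)$. Hence the last sum is at most $C(\sum s_j)(\|\nabla\theta\|_2+\sigma(\theta))$, and
$$\|\varphi\|^2\le C\big(\|\nabla\theta\|_2^2+\|\nabla\theta\|_2+\sigma(\theta)\big).$$
This gives (4.3) by homogeneity.

Finally, write $\theta=D_0\varphi+w$ with $w\in H^1(\mathbb R^3)$. The two gradients are orthogonal, so $\|w\|_6\le C\|\nabla\theta\|_2$. Together with (4.1) and Chebyshev's inequality, this yields (4.4). ∎

### 4.2. The volume of the cavities

A function with a very small gradient can equal $1$ on a large set only if this set is almost sealed off by the wall. We bound the volume of such sets by a concentration-compactness argument [Li]. We fix a smooth function $\zeta$ with $\mathbf 1_{B(0,1)}\le\zeta\le\mathbf 1_{B(0,2)}$, and set $\zeta_L=\zeta(\cdot/L)$.

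**Proposition 4.3.** *Let $\mathcal O_n$ satisfy (H). Let $\theta_n\in H^1(\mathbb R^3\setminus\Gamma_n)$ with $0\le\theta_n\le1$ and $\|\nabla\theta_n\|_2\to0$, and set $E_n=\{\theta_n=1\}$. Up to translations and to a subsequence,*
$$\limsup_n|E_n|\le\frac{4\pi}3,\qquad\lim_{L\to\infty}\limsup_n|E_n\setminus B(0,L)|=0 .$$

*Proof.* We replace $\theta_n$ by $(2\theta_n-1)_+$. By (4.4), it is then bounded in $L^1\cap L^\infty$. If $\sigma(\theta_n)\to0$, then $|E_n|\to0$ by (4.4) and we are done. Otherwise we translate and extract so that $\theta_n$ converges weakly to some $\rho\in L^1$, with $0\le\rho\le1$ and $\rho\neq0$.

*There is only one cluster.* Suppose that $\theta_n(\cdot+y_n)\rightharpoonup\rho'\neq0$, with $d_n=|y_n|\to\infty$ and $y_n/d_n\to\omega$. Fix $L$ and a real $k\neq0$. Let $\varphi_n,\varphi_n'$ be the jumps of $\zeta_L\theta_n$ and $\zeta_L(\cdot-y_n)\theta_n$. By Lemma 4.1, $d_n\mathcal N(k)(\varphi_n,\varphi_n')\to0$. On the other hand,
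$$4\pi d_ne^{-ikd_n}G_k(x-y_n-y)\longrightarrow e^{ik\omega\cdot(y-x)}\quad\text{in }C^\infty_{loc}.$$
Using (3.1), (3.3) and $\|\nabla\theta_n\|_2\to0$, we get
$$\int\rho\,\mathrm{div}(\zeta_L\nabla e^{-ik\omega\cdot x})\;\int\rho'\,\mathrm{div}(\zeta_L\nabla e^{ik\omega\cdot y})=0 .$$
Letting $L\to\infty$ gives $\hat\rho(k\omega)\hat\rho'(-k\omega)=0$. Letting $k\to0$ gives a contradiction.

Therefore $\sigma((1-\zeta_{L_n})\theta_n)\to0$ for every sequence $L_n\to\infty$. By (4.4), $|E_n\setminus B(0,2L_n)|\to0$. This proves the second assertion.

*The mass of the cluster.* Let $L_n\to\infty$ so slowly that $\tilde\theta_n=\zeta_{L_n}\theta_n$ satisfies $\int\tilde\theta_n\to\int\rho$. Then $\tilde\theta_n$ is tight and $\limsup|E_n|\le\int\rho$. We may assume that $\|\tilde\theta_n\|_2^2\to m\le\int\rho$.

By Lemma 4.1, the functions $g_n(\kappa)=\mathcal N(i\kappa)([\![\tilde\theta_n]\!],[\![\tilde\theta_n]\!])$ are locally uniformly bounded in $\mathrm{Re}\,\kappa>-1$. For $\kappa>0$, formula (3.2) shows that they converge to $\kappa^2m-\kappa^4P(\kappa)$, where
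$$P(\kappa)=\iint\frac{e^{-\kappa|x-y|}}{4\pi|x-y|}\rho(x)\rho(y)\,dx\,dy .$$
By Vitali's theorem, they converge in $\mathrm{Re}\,\kappa>-1$, and the limit is nonnegative on $(-1,0)$ by (H). Since $P(0^+)$ is finite, $P$ extends holomorphically to this half-plane.

The Laplace transform of a positive measure is singular at its abscissa of convergence [Wi, Ch. II]. So the integral $P(\kappa)$ converges for $\kappa>-1$, and $\kappa^2P(\kappa)\le m$ on $(-1,0)$. Monotone convergence and Proposition 3.2 give
$$\frac3{4\pi}\Big(\int\rho\Big)^2\le P(-1)\le m\le\int\rho .$$
Hence $\int\rho\le4\pi/3$. ∎

### 4.3. Radiation at low frequency

The next result says that slow oscillations carry no dipole, and that their monopoles are limited by the volume of the cavities.

**Proposition 4.4.** *For every $\eta>0$ there is $\varepsilon>0$ such that the following holds for all obstacles satisfying (H).*

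*(a) If $\mathcal N_0[\varphi]\le1$ and $\|\mathcal N_0\varphi\|\le\varepsilon$, then $|p(\varphi)|\le\eta$.*

*(b) Let $m\le125$. If $\mathcal N_0[\varphi_\alpha]\le\varepsilon^2$ for $1\le\alpha\le m$, and the matrix $(\mathcal M(\varphi_\alpha,\varphi_\beta))$ is at most the identity, then $\sum_\alpha\mathcal S_2[\varphi_\alpha]\le1/3+\eta$.*

*Proof.* We consider a sequence of counterexamples with $\varepsilon\to0$, omit its index, and extract subsequences freely. In case (a), we may take $\varphi$ real, and we set $m=1$ and $\varphi_1=\varphi$. Let $\psi_\alpha=D_0\varphi_\alpha$, $\Psi=\max_\alpha|\psi_\alpha|$ and $M=\varepsilon^{1/2}$. In both cases,
$$\int_{\{\Psi\le2M\}}|\nabla\psi_\alpha|^2=o(M^2).\tag{4.5}$$
This is clear in case (b). In case (a), let $T$ be the truncation of $\psi=\psi_1$ at the levels $\pm2M$. By (4.3),
$$\|\nabla T\|_2^2=\mathcal N_0(\varphi,[\![T]\!])\le C\varepsilon(\|\nabla T\|_2+M),$$
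so $\|\nabla T\|_2^2\le C\varepsilon^{3/2}$.

Set $\theta=\min(1,\Psi/M)$ and $\chi=\min(1,(\Psi/M-1)_+)$. By (4.5), their gradients tend to $0$ in $L^2$. The function $\chi$ has compact support and vanishes outside $E=\{\theta=1\}$. We apply Proposition 4.3 to $\theta$ and translate accordingly. We have $\Psi<2M$ wherever $\chi<1$, so (4.3) and (4.5) give
$$\|[\![(1-\chi)\psi_\alpha]\!]\|\to0,\qquad\|\psi_\alpha\nabla\chi\|_2\to0.\tag{4.6}$$

*Case (a).* By (4.1), (4.6) and (3.1), $p(\varphi)=-\int\chi\nabla\psi+o(1)$. Let $g=\zeta_Lx_1$, whose gradient is bounded uniformly in $L$. Then
$$\int\chi\,\partial_1\psi=\mathcal N_0(\varphi,[\![\chi g]\!])-\int g\nabla\psi\cdot\nabla\chi+O\big(|E\setminus B(0,L)|^{1/2}\big).$$
For fixed $L$, the first two terms tend to $0$. The last one is small when $L$ is large. The other coordinates are treated in the same way. So $p(\varphi)\to0$, a contradiction.

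*Case (b).* The functions $\chi\psi_\alpha$ are bounded in $L^2$ and tight in $L^1$. They converge weakly to some $\rho_\alpha\in L^1$. By Bessel's inequality,
$$\sum_\alpha\Big|\int\rho_\alpha\Big|^2\le\limsup\|\chi\|_2^2\le\frac{4\pi}3 .$$
By (4.6) and Lemma 4.1, we may replace $\varphi_\alpha$ by $[\![\chi\psi_\alpha]\!]$. Since $\nabla(\chi\psi_\alpha)\to0$ in $L^1$, formula (3.1) gives $\hat f_{\varphi_\alpha}(\xi)\to|\xi|^2\hat\rho_\alpha(\xi)$, boundedly on bounded sets.

For real $k$, the series (3.5) therefore converges to
$$\frac{k^5}{16\pi^2}\int_{\mathbb S^2}|\hat\rho_\alpha(k\omega)|^2d\omega=\frac{k^5}{4\pi}\Big|\int\rho_\alpha\Big|^2+o(k^5).$$
This series is uniformly bounded in $|k|\le1/2$, so its coefficients converge by Vitali's theorem. Hence $\sum_\alpha\mathcal S_2[\varphi_\alpha]$ has a limit which is at most $1/3$, a contradiction. ∎

### 4.4. Summing over the resonances

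Let $\Lambda$ be the list of resonances in $|z|\le\delta$. Let $X$ be the span of the corresponding solutions $U(t)$ of $\mathcal N(i\partial_t)U=0$. The operator $A=i\partial_t$ on $X$ is invertible and has spectrum $\Lambda$. Setting $U_j=(A^jU)(0)$, we have
$$\sum_j\mathcal N_jU_{j+m}=0\qquad(m\ge0).\tag{4.7}$$
With $\beta=\delta^{1/2}$, we equip $X$ with the norm
$$|U|^2=\mathcal N_0[U_0]+\sum_{j\ge1}\beta^{2-2j}\|U_j\|^2 .$$
Then $\|U_j\|\le\beta^{j-1}|U|$ for $j\ge1$. For small $\delta$, (4.1) and (4.7) give
$$\|\mathcal N_0U_0\|\le C\beta|U|,\qquad\mathcal N_0[U_1]\le C\beta^2|U|^2,\qquad\|A\|\le C\beta.\tag{4.8}$$

We now pair the equation with $\partial_tU$ and integrate by parts in time. The terms of even order are total derivatives. The term of order $2l+1$ is $\mathcal S_l[U_{l+1}]$ plus a total derivative. This produces a Hermitian form
$$\mathcal E[U]=\mathcal N_0[U_0]+\mathcal M[U_1]+\sum_{j\ge3}\sum_{0<m<j}\pm\,\mathcal N_j(U_m,U_{j-m})$$
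such that
$$\mathrm{Im}\,\mathcal E(AU,U)=-\sum_{l\ge1}\mathcal S_l[U_{l+1}].\tag{4.9}$$
By (4.1), the double sum in $\mathcal E$ is $O(\beta)|U|^2$.

We will use an elementary fact. If an operator $A$ on a finite-dimensional Hilbert space has spectral radius at most $\delta$, then
$$\|A\|\le\delta+2\|\mathrm{Im}\,A\|_{tr}.\tag{4.10}$$
Indeed, in an orthonormal basis where $A$ is triangular, the entries above the diagonal are those of $2i\,\mathrm{Im}\,A$.

**Lemma 4.5.** *If $\delta$ is small, then $C^{-1}|U|^2\le\mathcal E[U]\le C|U|^2$ on $X$, and $\|A\|\le C\delta$.*

*Proof.* First let $Y$ be an invariant subspace on which $\|A\|\le\beta/2$. On $Y$, the terms $j\ge2$ of $|U|^2$ add up to at most $\beta^{-2}|AU|^2\le|U|^2/4$. By (3.4) and (4.8), $\mathcal E$ is then comparable to $|\cdot|^2$ on $Y$. By (4.9), the trace norm of $\mathrm{Im}\,A$ in $(Y,\mathcal E)$ is at most
$$C\sum_{l\ge1}(2l+1)^34^l\beta^{2l}\le C\delta .$$
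By (4.10), $\|A\|\le C_1\delta$ on $Y$, with an absolute constant $C_1$.

We now argue by induction along a complete flag of invariant subspaces. Let $Y'\subset Y$ be consecutive, with $\|A\|\le C_1\delta$ on $Y'$. There is $z\in\Lambda$ with $(A-z)Y\subset Y'$. By (4.8), $\|A^2\|\le C\delta\beta=C\beta^3$ on $Y$. For $U\in Y$ with $|U|=1$, this reads
$$\mathcal N_0[U_2]+\sum_{j\ge3}\beta^{6-2j}\|U_j\|^2\le C\beta^6 .$$
Pairing (4.7) for $m=1$ with $U_1$ gives $\mathcal N_0[U_1]\le C\beta^3$. Pairing (4.7) for $m=0$ with $U_2$ gives $\mathcal M[U_2]\le|\mathcal N_0(U_0,U_2)|+C\beta^3\le C\beta^3$. Altogether $|AU|^2\le C\beta^3\le\beta^2/4$ for small $\delta$. The first step then applies to $Y$. ∎

*Proof of Theorem 1.1(i).* We work in the Hilbert space $(X,\mathcal E)$, and we set $Z=A^{-1}$ and $K=\mathrm{Im}\,Z$. By (4.9),
$$\mathcal E(KU,U)=\sum_{l\ge1}\mathcal S_l[U_l],\qquad\mathcal E(Z^*KZU,U)=\mathcal S_1[U_0]+\mathcal S_2[U_1]+\sum_{l\ge3}\mathcal S_l[U_{l-1}].$$
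Below, $o(1)$ refers to $\delta\to0$ and is uniform in the obstacle.

By (4.8) and Proposition 4.4(a), $\mathcal S_1[U_0]=o(1)\mathcal E[U]$, and this form has rank at most $3$. By Lemma 4.5, $\|U_j\|\le(C\delta)^{j-1}|U|$. Using the bound on the ranks, we see that $K$ and the sum over $l\ge3$ both have trace norm $O(\delta^2)$.

The form $\mathcal S_2[U_1]$ has rank at most $125$, so its trace is a sum over at most $125$ orthonormal vectors $U$. Moreover $\mathcal M[U_1]\le(1+C\beta)\mathcal E[U]$ and $\mathcal N_0[U_1]\le C\beta^2\mathcal E[U]$. By Proposition 4.4(b), this trace is at most $1/3+o(1)$. Hence
$$\mathrm{tr}(Z^*KZ)\le\tfrac13+o(1).$$

Expanding $Z=\mathrm{Re}\,Z+iK$ gives the identity
$$\mathrm{Im}\,\mathrm{tr}\,Z^3=3\,\mathrm{tr}(Z^*KZ)-4\,\mathrm{tr}\,K^3 .$$
Its scalar case, summed over the eigenvalues $1/z$, reads
$$\sum_\Lambda\mathrm{Im}\,z^{-3}=3W(\Lambda)-4\sum_\Lambda(\mathrm{Im}\,z^{-1})^3.\tag{4.11}$$
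The numbers $\mathrm{Im}\,z^{-1}$ are positive and add up to $\mathrm{tr}\,K=O(\delta^2)$. Therefore $W(\Lambda)=\mathrm{tr}(Z^*KZ)+O(\delta^6)\le\frac13+o(1)$. ∎

## 5. Building the instrument

This section proves Theorem 1.1(ii). A small ball settles the case where $\Lambda$ is empty. Otherwise, we scale so that $W(\Lambda)=1/3$. Then $R\le(1-\eta)^{1/3}$, and we may assume equality, since increasing $R$ strengthens the conclusion.

Let $2N$ be the length of $\Lambda$. Since $|z|\le\delta$ on $\Lambda$, we have $\sum_\Lambda|\mathrm{Im}\,z|\le\delta^4$ and $\sum_\Lambda\mathrm{Im}\,z^{-1}\le\delta^2$. By (4.11), $\sum_\Lambda\mathrm{Im}\,z^{-3}=1+O(\delta^6)$. We fix $r_0=\eta^{1/3}$ and a number $b$ with $(1+\eta)^{1/3}<b<1/R$. No constant below depends on $N$ until Section 5.3.

We first solve the problem for a radial model, then we pierce actual holes.

### 5.1. A radial model

Take radii $r_0<r_1<\dots<r_n=a$ with $1\le a\le2$, numbers $x_1,\dots,x_n>0$, and $\tau\in[0,1]$. The intervals $(r_{i-1},r_i)$ are the chambers, and we set $m_i=(r_i^3-r_{i-1}^3)/3$. We solve
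$$u'=\frac{\tau q}{r^2},\qquad q'=-k^2r^2u,\qquad u(r_i^+)=u(r_i^-)+x_iq(r_i),\qquad(u,q)(r_0)=(1,0),$$
with $q$ continuous. Writing $u_+=u(a^+)$, we define the entire function
$$F(k)=q(a)+a(1-ika)u_+ .$$
For $\tau=1$, the zeros of $F$ are the values of $k$ for which $u$ continues as a multiple of $e^{ikr}/r$. For $\tau=0$, the function $u$ is constant in each chamber, and the model is a Stieltjes string.

In $L^2((r_0,a),r^2dr)$, consider the form
$$\mathfrak q[u]=\tau^{-1}\int|u'|^2r^2dr+\sum_i\frac{|u(r_i^+)-u(r_i^-)|^2}{x_i}+a|u_+|^2 .$$
When $\tau=0$, it is restricted to piecewise constant functions. Let $\lambda_1<\lambda_2<\dots$ be its eigenvalues under the condition $u_+=0$, with normalised eigenfunctions $e_j$, and set $\mu_j=|\langle1,e_j\rangle|^2$. The $\lambda_j$ are the zeros of $u_+$ as a function of $k^2$, and they are simple. Expanding $u-u_+$ in the basis $(e_j)$ gives
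$$q(a)=-k^2w(k^2)u_+,\quad w(\lambda)=\sum_j\frac{\mu_j\lambda_j}{\lambda_j-\lambda},\quad\sum_j\mu_j=\frac{a^3-r_0^3}3,\quad\sum_j\mu_j\lambda_j=\frac1{x_n}.\tag{5.1}$$

In each chamber, Wirtinger's inequality for $r(u-u(r_i^-))$ gives
$$\int|u-u(r_i^-)|^2r^2dr\le\frac{a^2}2\int|u'|^2r^2dr.\tag{5.2}$$
By the min-max principle, $\lambda_{n+1}\ge2/a^2$. We set $\lambda_j=\infty$ if there are fewer than $j$ eigenvalues.

**Lemma 5.1.** *Let $\delta$ be small, and assume that $F$ vanishes on $\Lambda$, with multiplicities.*

*(a) For any core radius $r_0$, we have $\lambda_N\le25\delta^2$. In particular $n\ge N$.*

*(b) If $n=N$, $r_0^3=\eta$ and $a\le b$, then $F$ has no other zero in $|k|\le R$. Moreover $a^3=1+\eta+O(\delta^2)$, and $m_ix_i\ge1$ for all $i$.*

*Proof.* (a) The zeros in $\Lambda$ give a $2N$-dimensional space of solutions $u(t)$ of
$$\langle u_{tt},v\rangle+\mathfrak q(u,v)+a^2\,\partial_tu_+\,\overline{v_+}=0\qquad\text{for all }v.$$
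The energy $\mathcal E=\mathfrak q[u]+\|u_t\|^2$ decreases with time and defines a norm on this space. For this norm, $A=i\partial_t$ satisfies $\mathrm{Im}\,A\le0$, so $\|\mathrm{Im}\,A\|_{tr}=\sum_\Lambda|\mathrm{Im}\,z|$. By (4.10), $\|A\|\le2\delta$.

Suppose that $\lambda_N>25\delta^2$. If $v-v_+$ is orthogonal to the $e_j$ with $j<N$, then
$$\|v\|\le(\lambda_N^{-1/2}+C)\,\mathfrak q[v]^{1/2}\le\mathfrak q[v]^{1/2}/4\delta .$$
By counting dimensions, some nonzero solution satisfies this condition for both $v=u(0)$ and $v=u_t(0)$. At $t=0$, we get $\|u_t\|^2\le\mathcal E/4$. The equation with $v=u$ gives $\mathfrak q[u]\le(1/2+4\delta)\mathcal E$. This is a contradiction.

(b) By (a) and (5.2), each unit vector in the span of $e_1,\dots,e_N$ is within $O(\delta)$ of the piecewise constant functions. These two spaces have the same dimension, so the converse also holds. Hence $\sum_{j>N}\mu_j=O(\delta^2)$. By (5.1), it follows that
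$$F(k)=u_+\big(a(1-ika)+O(\delta^2)\big)\qquad\text{for }10\delta\le|k|\le1/a .$$
Since $Rb<1$, $F$ has no zero in $10\delta\le|k|\le R$. By Rouché's theorem, it has exactly $2N$ zeros in $|k|<10\delta$.

Let $H(k)=F(k)/F(-k)$. By (5.1), near $k=0$,
$$\log H=-2ika-2ik^3\big(w(0)-a^3/3\big)+O(k^5),\tag{5.3}$$
and here $w(0)-a^3/3=-r_0^3/3$. On the circle $|k|=1/2a$, we have $H'/H=-2ia/(1+k^2a^2)+O(\delta^2)$. The residue theorem for $k^{-3}H'/H$ gives
$$a^3+O(\delta^2)=r_0^3+\sum_\Lambda\mathrm{Im}\,z^{-3}.$$

Finally, fix $i$, and impose $u_+=0$ and the $N-1$ conditions $u(r_l^-)=0$ for $l\neq i$. Then $|u(r_i^-)|^2\le(x_i+1/r_i)\mathfrak q[u]$. With (5.2), this gives $\|u\|^2\le C(1+m_ix_i)\mathfrak q[u]$. So $C(1+m_ix_i)\ge1/\lambda_N$, and (a) shows that $m_ix_i\ge1$. ∎

### 5.2. Tuning the model

We now take $n=N$ and $r_0=\eta^{1/3}$. Let $\mathcal U\subset\mathbb R^{2N}$ be the open set of parameters $\xi=(r_1,\dots,r_N,x_1,\dots,x_N)$ with $1<r_N<b$. Let $\mathcal W\subset[0,1]\times\mathcal U$ be the open set where $F$ has exactly $2N$ zeros in $|k|<R$ and none on $|k|=R$.

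On $\mathcal W$, let $P_{\tau,\xi}$ be the monic polynomial with these zeros, and let $P_\Lambda$ be the monic polynomial with zeros $\Lambda$. The map
$$\Phi_\tau(\xi)=P_{\tau,\xi}-P_\Lambda$$
is continuous. It takes values in the $2N$-dimensional real space of polynomials of degree less than $2N$ which satisfy $P(-\bar k)=\overline{P(k)}$.

**Proposition 5.2.** *The zero set of $\Phi$ is compact in $\mathcal W$, and the Brouwer degree of $\Phi_1$ at $0$ is $\pm1$.*

*Proof.* *Compactness.* By Lemma 5.1(b), the zero set consists of all $(\tau,\xi)\in[0,1]\times\mathcal U$ for which $F$ vanishes on $\Lambda$. On this set, $a$ stays away from $1$ and $b$. Since $m_ix_i\ge1$ and $m_i\le C$, it suffices to bound the $x_i$ from above.

Suppose that, along a sequence of zeros, $\tau$ and the radii converge, $x_s\to\infty$, and the $x_i$ with $i>s$ converge in $[0,\infty)$. For $i>s$, the limits of $m_i$ and $x_i$ are positive, again because $m_ix_i\ge1$. Formula (5.1) for the first $s$ chambers gives
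$$\Big|\frac{q(r_s)}{u(r_s^+)}\Big|\le\frac{|k|^2}{x_s|\mathrm{Im}\,k^2|}.$$
Hence $F/u(r_s^+)$ converges, locally uniformly in $\{k^2\notin\mathbb R\}$, to the function $F_*$ of a model with only $N-s$ chambers. If $s=N$, then $F_*=a(1-ika)$. Since $\Lambda$ avoids both axes, $F_*$ vanishes on $\Lambda$ with multiplicities. This is impossible, by Lemma 5.1(a) if $s<N$ and directly if $s=N$.

*The degree.* By homotopy invariance [De], we may take $\tau=0$. Then $F=a\prod(1-k/z)$ is a polynomial of degree $2N+1$. Comparing with $F'(0)=-ia^2$ and with (5.3), we get
$$a=\sum\mathrm{Im}\,z^{-1},\qquad3w(0)=a^3+\sum\mathrm{Im}\,z^{-3},\tag{5.4}$$
where the sums run over all the zeros. If $F$ vanishes on $\Lambda$, its last zero is imaginary by symmetry. Since $3w(0)=a^3-r_0^3$, this zero is $-i\kappa$ with
$$\kappa^{-3}=r_0^3+\sum_\Lambda\mathrm{Im}\,z^{-3}.$$
This determines $a$ and $F$. The odd and even parts of $F$ then determine $u_+$ and $q(a)$ as polynomials in $\lambda=k^2$. The $m_i$ and $x_i$ are read from the continued fraction
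$$\frac{u_+}{q(a)}=x_N+\cfrac1{-\lambda m_N+\cfrac1{x_{N-1}+\dots+\cfrac1{-\lambda m_1}}}\;.\tag{5.5}$$
So $\Phi_0$ has at most one zero.

Conversely, define $\kappa$, $a$, $F$, $u_+$ and $q(a)$ by these formulas. All the zeros of $F$ lie in $\mathrm{Im}\,k<0$. By the Hermite–Biehler theorem [Gan, Ch. XV], the polynomials $q(a)+au_+$ and $u_+$ each have $N$ positive simple zeros in $\lambda$, and these interlace, starting with a zero of the former. Therefore
$$-\frac{q(a)}{\lambda u_+}=\sum_{j=1}^N\frac{c_j}{\lambda_j-\lambda}\qquad\text{with }c_j>0 .$$
By Stieltjes' theorem [Gan, Ch. XV], the expansion (5.5) exists and has positive coefficients. By (5.4), $3\sum m_i=a^3-r_0^3$, so the $m_i$ define radii with $r_N=a$. Since $a=(1+\eta)^{1/3}+O(\delta^2)$, we obtain a zero of $\Phi_0$ in $\mathcal U$.

This construction depends smoothly on the coefficients of $P_\Lambda$. It thus provides a smooth local right inverse of the smooth map $\Phi_0$. The zero is nondegenerate, and the degree is $\pm1$. ∎

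### 5.3. Piercing the walls

We approximate the model with $\tau=1$ by thick sieves, in the spirit of [DV]. Choose smooth functions $\beta_n\le1$ on $\mathbb S^2$, with $0$ as a regular value, such that the sets $A_n=\{\beta_n<0\}$ and $A_n'=\{\beta_n<1\}$ satisfy
$$0<\vartheta_n:=\frac{|A_n|}{4\pi}\to0,\qquad|A_n'\setminus A_n|=o(\vartheta_n),\qquad\sup_{\|g\|_{H^{1/2}}\le1}\Big|\int_{\mathbb S^2}\Big(\frac{\mathbf 1_{A_n}}{\vartheta_n}-1\Big)|g|^2\Big|\to0.\tag{5.6}$$
This is possible because the functions $|g|^2$ form a relatively compact subset of $L^1$. For each given $\vartheta_n$, it suffices to take for $A_n$ a fine and equidistributed union of small discs.

For $\xi\in\mathcal U$, set $d_i=\vartheta_nx_ir_i^2$. The $i$-th wall is
$$\{r\omega:\ (2s-1)^2\le\beta_n(\omega)\},\qquad s=(r_i-r)/d_i .$$
It lies in the layer $r_i-d_i\le r\le r_i$, and its holes are above $A_n$. Let $\mathcal O_n(\xi)$ be the union of the $N$ walls and the ball $r\le r_0$. For $\xi$ in a compact subset of $\mathcal U$ and $n$ large, this is an obstacle contained in $B(0,b)$.

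Let $T_k$ act on the harmonics of degree $\ell$ on $\partial B(0,b)$ as multiplication by $t_\ell(kb)/b$. By Lemma 3.3, $T_k-T_0$ is a holomorphic family of bounded operators on $L^2$ for $|k|<1/b$. We equip $V_n=H^1(B(0,b)\setminus\mathcal O_n)$ with the scalar product
$$\int(\nabla u\cdot\nabla\bar v+u\bar v)+\langle T_0u,v\rangle .$$
Let $J_n:V_n\to L^2(B(0,b))\oplus L^2(\partial B(0,b))$ be given by the extension by zero and the trace, and set $\mathcal K_n=J_nJ_n^*$. With multiplicities, the resonances of $\mathcal O_n$ in $|k|<1/b$ are the characteristic values of
$$\mathrm{Id}-\mathcal K_nL(k),\qquad L(k)=(1+k^2)\oplus(T_0-T_k).$$

We define $V$, $J$ and $\mathcal K$ in the same way on the shell $r_0<r<b$ cut along the spheres $r=r_i$, adding the term $\sum_ix_i^{-1}\int_{\mathbb S^2}[\![u]\!]\overline{[\![v]\!]}\,d\omega$ to the scalar product. The operators $\mathcal K_n$ and $\mathcal K$ are compact. They are norm-continuous in $\xi$, as one sees by a piecewise affine change of the variable $r$.

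**Lemma 5.3.** *We have $\|\mathcal K_n-\mathcal K\|\to0$, uniformly for $\xi$ in compact subsets of $\mathcal U$.*

*Proof.* Let $\xi_n\to\xi$ and $g_n\rightharpoonup g$. It suffices to show that $\mathcal K_n(\xi_n)g_n\to\mathcal K(\xi)g$ strongly.

The functions $u_n=J_n^*g_n$ are bounded in $V_n$. We identify the chambers and the outer shell with their limits by radial affine maps. Up to a subsequence, $u_n$ converges weakly in $H^1$ on each of them to some $u\in V$. Its traces on the faces of the layers are bounded in $H^{1/2}$ and converge in $L^2$. Each point of air in a layer is joined to a face by a radial segment of air of length at most $d_i$. So the $L^2$ norm of $u_n$ in the layers tends to $0$, and $J_nu_n\to Ju$.

Let $v\in V$ be smooth up to the boundary of each piece. We transport it to the perturbed chambers and interpolate it linearly in $s$ across the layers. This gives $v_n\in V_n$ with $J_nv_n\to Jv$.

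Consider $\int\nabla u_n\cdot\nabla\bar v_n$ over the air of the $i$-th layer, which lies above $A_n'$. The tangential derivatives contribute $O(d_i^{1/2})$. The radial derivatives above $A_n'\setminus A_n$ contribute $O((|A_n'\setminus A_n|/d_i)^{1/2})=o(1)$. Above $A_n$, the radial derivatives contribute
$$\frac1{x_i\vartheta_n}\int_{A_n}[\![u_n]\!]\overline{[\![v]\!]}\,d\omega+o(1),$$
where $[\![u_n]\!]$ is the difference of the traces on the two faces. By (5.6) and polarisation, this tends to $x_i^{-1}\int[\![u]\!]\overline{[\![v]\!]}\,d\omega$.

Passing to the limit in $\langle u_n,v_n\rangle_{V_n}=\langle g_n,J_nv_n\rangle$, we obtain $u=J^*g$. ∎

*Proof of Theorem 1.1(ii).* We first identify the characteristic values of $\mathrm{Id}-\mathcal KL(k)$ in $|k|\le R$ by separation of variables. A solution of degree $\ell\ge1$ satisfies
$$\int_{r_0}^b\Big(r^2|u'|^2+\big(\ell(\ell+1)-k^2r^2\big)|u|^2\Big)dr+\sum_i\frac{|[\![u]\!](r_i)|^2}{x_i}+b\,t_\ell(kb)|u(b)|^2=0 .$$
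Since $|k|b<1$ and $\mathrm{Re}\,t_\ell>0$, taking the real part gives $u=0$. In degree $0$, we recover the model with $\tau=1$. So the characteristic values are the zeros of $F$, with multiplicities.

By Proposition 5.2, there is an open set $\mathcal U'$, relatively compact in $\{\xi:(1,\xi)\in\mathcal W\}$, which contains all the zeros of $\Phi_1$ and on which $\Phi_1$ has degree $\pm1$. We use Lemma 5.3 and the Rouché theorem of Gohberg and Sigal [GS]. For $n$ large and all $\xi\in\overline{\mathcal U'}$, the obstacle $\mathcal O_n(\xi)$ has exactly $2N$ resonances in $|k|\le R$. The monic polynomial $P^n_\xi$ with these zeros is continuous in $\xi$ and converges uniformly to $P_{1,\xi}$.

For $n$ large, the map $\xi\mapsto P^n_\xi-P_\Lambda$ therefore has degree $\pm1$ on $\mathcal U'$, and it vanishes at some $\xi$. The obstacle $\mathcal O_n(\xi)$ lies in $B(0,1/R)$, and its resonances in $|z|\le R$ are exactly $\Lambda$. ∎
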